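\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\normalsize EFFICIENT AND ADAPTIVE INFERENCE IN LINEAR REGRESSION MODELS WITH MANY COVARIATES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine how precisely a regression coefficient can be estimated when the number of controls is proportional to the sample size $n$. We find the local asymptotic minimax variance for an arbitrary matrix of controls and an unknown error distribution, and construct an estimator that attains it. The error distribution may vary with the controls within any class of metric entropy $o(n)$, and this order cannot be improved. The main restriction is that the regressor of interest is a linear function of the controls plus noise that is independent of the errors. With identically distributed errors, least squares is efficient if and only if they are normal, whatever the controls. Under heteroskedasticity, our estimator is at least as precise as infeasible generalized least squares. A companion test has the same local power and controls size under arbitrary errors.
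\end{abstract}

\section{Introduction}

In many applied regressions the number of control variables, $q$, is a sizeable fraction of the sample size, $n$. The least-squares estimator of a coefficient of interest can still be asymptotically normal. Cattaneo, Jansson and Newey (2018), Kline, Saggio and S{\o}lvsten (2020) and Jochmans (2022) showed how to attach heteroskedasticity-robust standard errors to it. Their results tell us how precise least squares is. They leave open how precise an estimator can be.

With few controls the answer is classical. An unknown skedastic function can be estimated well enough to mimic generalized least squares (Carroll 1982; Robinson 1987). An unknown error density can be estimated well enough to mimic maximum likelihood (Stein 1956; Stone 1975; Bickel 1982). Both arguments need the residuals to be close to the errors. When $q/n$ does not vanish they are not close, and the classical information bound is out of reach even if the error density is known (Bean et al.\ 2013; Donoho and Montanari 2016). The available optimality results for this regime concern controls drawn from special random ensembles. They do not apply to the dummies, interactions and series terms that motivate many-covariate asymptotics.

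This paper gives an efficiency theory for arbitrary controls. The only condition on them is that $q/n$ stays below one. We show that the efficiency bound is the inverse of a Fisher information carried by the whole vector of residuals. We construct an estimator that attains the bound without knowledge of the error distribution, together with a consistent standard error. The errors need not have a density. Their law may change across observations, provided that the set of candidate laws has metric entropy $o(n)$. One theorem thus extends both classical adaptation results to proportionally many controls.

The construction does not attempt to recover the individual errors. It treats the residual vector as one draw from a distribution of dimension $n-q$, and estimates the score of that distribution by the score of a mixture over candidate laws. The mixture is within $o(n)$ of the truth in relative entropy. After a small amount of Gaussian noise is added, this forces the two scores to be close on average over coordinates. Closeness on average is enough because the regressor of interest contains independent noise.

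That last feature is the main restriction. The errors may depend on the controls, but not on the part of the regressor that the controls leave unexplained. Also, the estimator is randomized, and we do not claim that it can be computed quickly for every class of error laws.

Section 2 contains the model and the main results. Section 3 relates them to earlier work, and Section 4 works out three special cases. Section 5 concludes. The proofs are in the appendix.

\section{Efficient inference with many regressors}

\subsection{Framework}

We observe the $n$-vectors $y$ and $x$ and an $n\times q$ matrix $W$ of rank $q$, where
\begin{equation}\label{model}
y=x\beta+W\gamma+\varepsilon,\qquad x=W\alpha+V .
\end{equation}
The scalar $\beta$ is of interest, and $\alpha$ and $\gamma$ are unrestricted. We condition on $W$ and mostly suppress dependence on $n$. Let
$$
M:=I-W(W'W)^{-1}W',\qquad \hat v:=Mx=MV,
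$$
and let $\mathcal M$ be the range of $M$, which has dimension $m:=n-q$. Norms are Euclidean for vectors and spectral for matrices, and $\|\cdot\|_F$ is the Frobenius norm. In the assumptions, $C$ is a constant that does not depend on $n$.

\begin{assumption}[Sampling]
The vectors $V$ and $\varepsilon$ are independent and $\E(V)=0$. The observations are partitioned into strata of size at most $C$, and both vectors are independent across strata.
\end{assumption}

\noindent
Because we condition on $W$, the laws of $V_i$ and $\varepsilon_i$ may depend on the controls. Dependence within strata is unrestricted. The errors need not have mean zero, so they can absorb misspecification of the outcome equation. A leading case is a treatment with a constant effect that is randomized with probabilities linear in the controls.

\begin{assumption}[Design]
We have $q/n\le 1-1/C$, $\max_i\E(V_i^4+\varepsilon_i^4)\le C$, and $S:=\E(VV')\succeq I/C$.
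\end{assumption}

\noindent
There is no condition on leverage. The first two assumptions imply that $\|S\|$ is bounded.

Let $F$ be the law of the vector $\varepsilon$. We measure the distance between two such laws by
$$
d(F,\tilde F):=\inf\big(\E\|\varepsilon-\tilde\varepsilon\|^2/n\big)^{1/2},
$$
where the infimum is over couplings of $\varepsilon\sim F$ and $\tilde\varepsilon\sim\tilde F$.

\begin{assumption}[Complexity]
The law $F$ belongs to a known set $\mathcal F_n$ whose members satisfy the conditions on $\varepsilon$ above. For some $\eta_n\to0$ there are $F_1,\ldots,F_N\in\mathcal F_n$, with $\log N\le n\eta_n^2$, such that every member of $\mathcal F_n$ is within distance $\eta_n$ of one of them.
\end{assumption}

\noindent
Equivalently, the logarithm of the covering number of $\mathcal F_n$ is $o(n)$ at each fixed radius. No rate is required. The assumption holds for the set of all i.i.d.\ error laws with a given bound on the fourth moment. Section 4 gives much larger sets, and shows that $o(n)$ cannot be replaced by $cn$ for any $c>0$.

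\subsection{The information bound}

Let $Z\sim N(0,I)$ be independent of the data. For $t>0$ write $F^t$ for the law of $\varepsilon+\sqrt t Z$. The vector $u:=M(\varepsilon+\sqrt tZ)$ has a density and a score on $\mathcal M$,
\begin{equation}\label{density}
p_t(u):=(2\pi t)^{-m/2}\int e^{-\|u-Me\|^2/(2t)}\,F(de),\qquad \rho_t(u):=-\nabla\log p_t(u)\in\mathcal M .
\end{equation}
Define
$$
J_t:=\E\big(\rho_t(u)\rho_t(u)'\big),\qquad \I_n(t):=\frac{\tr(SJ_t)}{n}.
$$
The function $\I_n$ is nonincreasing, and we put $\I_n(0):=\lim_{t\downarrow0}\I_n(t)$.

\begin{theorem}[Information bound]\label{t1}
Let Assumptions 1--2 hold for $F$, and let the errors have law $F^t$ with $t>0$. For every estimator $\tilde\beta$, every $\beta_0$ and every $K>0$,
$$
\sup_{|\beta-\beta_0|\le K/\sqrt n}\ \sup_\gamma\ \E\min\{n(\tilde\beta-\beta)^2,\,4K^2\}\ \ge\ \frac1{\I_n(t)+\pi^2/K^2}.
$$
If $F$ has a density, the same holds for $t=0$.
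\end{theorem}

\noindent
The estimator may be randomized, and it may use the laws of $x$ and of the errors. This bound is the easier half of the theory. The substance lies in showing that it can be attained when those laws are unknown.

\subsection{Adaptive estimation}

Let $\hat p_t$ and $\hat\rho_t$ be defined as in \eqref{density}, with $F$ replaced by the mixture $N^{-1}\sum_kF_k$. Choose $\tau\in(0,1]$. Draw $Z$ once, and independently draw $t$ from the uniform distribution on $[\tau,2\tau]$. For a candidate value $b$ of the coefficient, set
$$
u(b):=M(y-xb+\sqrt tZ),\qquad T(b):=\frac{\hat v'\hat\rho_t(u(b))}{\sqrt n}.
$$
Let $\bar\beta$ be the least-squares estimator, rounded to the nearest multiple of $n^{-1/2}$. Our estimator takes one secant step from $\bar\beta$:
$$
\hat\beta:=\bar\beta+\frac{T(\bar\beta)}{\sqrt n\,\hat\I},\qquad \hat\I:=T(\bar\beta)-T(\bar\beta+n^{-1/2}).
$$
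(Put $\hat\beta:=\bar\beta$ if $\hat\I\le0$.) It depends on the data only through $\hat v$ and $My$, so its distribution is free of $\alpha$ and $\gamma$.

\begin{theorem}[Adaptive estimation]\label{t2}
Let Assumptions 1--3 hold. There is a sequence $\underline\tau_n\to0$, which depends only on $C$ and $(\eta_n)$, such that for any choice $\tau=\tau_n\in[\underline\tau_n,1]$,
$$
\sqrt{n\I_n(t)}\,(\hat\beta-\beta)\overset d\to N(0,1),\qquad \hat\I/\I_n(t)\overset p\to1 .
$$
The convergence is uniform over $W$, the coefficients, the law of $V$, and $F\in\mathcal F_n$.
\end{theorem}

\noindent
Hence $\hat\beta\pm1.96/(n\hat\I)^{1/2}$ is an asymptotically exact $95\%$ confidence interval. Any fixed $\tau$ gives valid inference. Letting $\tau$ tend to zero slowly gives efficiency, as we now make precise.

Fix sequences of designs, of laws for $V$ and of error laws $F$. Suppose that $\I_n(t)\to\I(t)$ for every $t>0$. By Helly's selection theorem this always holds along a subsequence. Let
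$$
\I_*:=\lim_{t\downarrow0}\I(t)\in(0,\infty].
$$
The local asymptotic risk of a sequence of estimators at $F$ is
$$
R(\tilde\beta):=\lim_{r\downarrow0}\ \lim_{K\to\infty}\ \limsup_{n\to\infty}\ \sup\ \E\min\{n(\tilde\beta-\beta)^2,K\},
$$
where the supremum is over $\beta$, $\gamma$ and all error laws $\tilde F\in\mathcal F_n$ with $d(\tilde F,F)\le r$.

\begin{theorem}[Efficiency]\label{t3}
Let Assumptions 1--3 hold, and suppose that for some $t_0>0$ the set $\mathcal F_n$ contains $F^t$ for all $t\le t_0$. Every sequence of estimators satisfies $R(\tilde\beta)\ge1/\I_*$. If $\tau_n\to0$ and $\tau_n\ge\underline\tau_n$, then $R(\hat\beta)=1/\I_*$.
\end{theorem}

\noindent
The added condition is harmless. Adjoining $F^t$, for $t\le 1$, to $\mathcal F_n$ for each of its members preserves the assumptions, with new constants.

By Theorem \ref{t1}, a researcher who knows $F$ faces the bound $1/\I_n(0)$. The next result gives two broad cases in which this knowledge is worth nothing asymptotically.

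\begin{proposition}[No cost of adaptation]\label{p1}
We have $\I_n(0)\to\I_*$ in each of the following cases.
\begin{itemize}
\item[(i)] $F$ has a density $e^{-\psi}$ with $0\preceq\nabla^2\psi\preceq CI$.
\item[(ii)] $F=G^s$, where the information functions of the laws $G$ converge pointwise, and $s>0$ lies outside a countable set determined by their limit.
\end{itemize}
\end{proposition}

\noindent
Case (i) includes heteroskedastic normal and logistic errors with scales bounded away from zero. Case (ii) covers errors of any shape that contain a normal component, for all but countably many values of its variance.

To compute $\hat\rho_t$ one must evaluate \eqref{density} and its gradient for each $F_k$. These have closed forms when $F_k$ is normal. They are log-concave integrals when $F_k$ is log-concave, and randomized polynomial-time approximations then exist (Lov\'asz and Vempala 2006). In the i.i.d.\ case, $N$ can be taken to grow arbitrarily slowly.

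\subsection{Robust inference}

A researcher may doubt that $F$ lies in $\mathcal F_n$. The following test does not rely on this for its size. Let $r(b)$ be the point closest to $\hat\rho_t(u(b))$ in the convex set $\{r\in\mathcal M:\max_i|r_i|\le\log n\}$, and define
$$
Q(b):=\frac{\hat v'r(b)}{\max\{\hat\Sigma(b),n^{3/4}\}^{1/2}},\qquad
\hat\Sigma(b):=\sum_{i=1}^n r_i(b)^2\,\frac{x_i\hat v_i}{M_{ii}} .
$$
Here $\hat\Sigma$ is the variance estimator of Kline, Saggio and S{\o}lvsten (2020) and Jochmans (2022), applied to the equation for $x$. It needs conditions similar to theirs.

\begin{theorem}[Robust inference]\label{t4}
Let the $V_i$ be independent with mean zero, $\E(V_i^4)\le C$ and $\E(V_i^2)\ge1/C$. Suppose that $\min_iM_{ii}\ge1/C$ and $\|W\alpha\|^2\le Cn$.
\begin{itemize}
\item[(i)] For every $z>0$, uniformly over all random vectors $\varepsilon$ independent of $V$,
$$\limsup_n\Pr(|Q(\beta)|>z)\le\Pr(|N(0,1)|>z).$$
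\item[(ii)] If Assumptions 1--3 also hold, then $\underline\tau_n$ can be chosen so that, for $\tau_n\in[\underline\tau_n,1]$ and every nonrandom $b=\beta+O(n^{-1/2})$,
$$Q(b)=(n\hat\I)^{1/2}(\hat\beta-b)+o_p(1).$$
\end{itemize}
\end{theorem}

\noindent
Part (i) permits any heteroskedasticity in the controls, any dependence among the errors, and infinite moments. By part (ii), this protection costs no local power relative to the Wald test based on $\hat\beta$.

\section{Connections to the literature}

\paragraph{Standard errors with many covariates.}
Cattaneo, Jansson and Newey (2018), Kline, Saggio and S{\o}lvsten (2020) and Jochmans (2022) estimate the variance of least squares. Dobriban et al.\ (2018) study the Hadamard variance estimator, and Koles\'ar et al.\ (2026) treat quadratic forms with clustered data. These papers take the point estimator as given. Our model is narrower than that of Jochmans (2022) in two respects: his errors may be heteroskedastic in $x$, and his first stage may be nonlinear. In return we obtain optimality among all estimators, and errors may be correlated within strata.

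\paragraph{Adaptive estimation.}
The results of Stone (1975), Bickel (1982), Carroll (1982) and Robinson (1987) are for a fixed number of regressors. So are the recent treatments by Athey et al.\ (2023) and Feng et al.\ (2024). The efficient score for one observation is then a function of its own residual. Here it generally depends on all the residuals. We borrow from this literature the discretized one-step estimator, which is due to Le Cam. Basing validity on the randomness of the regressor of interest follows Robins, Mark and Newey (1992) and Rosenbaum (2002).

\paragraph{Optimality in proportional dimension.}
The closest work is Bean et al.\ (2013), who found the best M-estimator for Gaussian regressors and a known log-concave error density. The distribution theory is in El Karoui et al.\ (2013) and Donoho and Montanari (2016). Barbier et al.\ (2019) computed Bayes risks for i.i.d.\ designs and a known error law, and Bellec and Koriyama (2025) select a loss from the data under Gaussian design. Lei, Bickel and El Karoui (2018) prove normality of M-estimators for certain fixed designs. More recently, Zhou, Venkataramanan and Zou (2026) analyze Huber regression under heteroskedasticity, and Compton and Schramm (2026) study rates and algorithms for regression with unknown noise. We know of no earlier efficiency bound that is attained for arbitrary controls with $q$ proportional to $n$, even for a known non-normal error law.

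\paragraph{Origins of the tools.}
Mixing over a net to bound relative entropy is as in Yang and Barron (1999). The passage from relative entropy to scores is Verd\'u's (2010) identity. Adding Gaussian noise of random variance to make posterior overlaps concentrate is a device from the study of spin glasses and Bayesian inference; see Barbier and Macris (2019). Our use of two posterior draws follows proofs that random projections are nearly normal (Diaconis and Freedman 1984; Reeves 2017). The continuity of entropy in $d$ is from Polyanskiy and Wu (2016). What is new is their combination into local asymptotic normality and adaptation for an arbitrary design.

\section{Examples}

We assume here that the limits below exist, and write $a:=\lim_n\tr(MS)/n$. For a scalar random variable $U$, let
$$
\mathcal J(U):=\sup_\phi\,\{2\E\phi'(U)-\E\phi(U)^2\},
$$
with $\phi$ ranging over smooth functions of compact support. This is the Fisher information for location, possibly infinite. As a supremum of weakly continuous functionals, it is weakly lower semicontinuous.

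\paragraph{Identically distributed errors.}
Let $\mathcal F_n$ consist of all i.i.d.\ laws with fourth moment at most $C$. The marginal laws form a compact set in the quadratic Wasserstein metric. The covering numbers of $\mathcal F_n$ are therefore bounded in $n$, and Assumption 3 holds. If the errors have mean zero and variance $\sigma^2$, the asymptotic variance of least squares is $\sigma^2/a$.

\begin{proposition}[Least squares]\label{p2}
Let Assumptions 1--2 hold, and let the errors be i.i.d.\ from a fixed law with mean zero and variance $\sigma^2>0$. Then
$$
a/\sigma^2\ \le\ \I_*\ \le\ a\,\mathcal J(\varepsilon_1).
$$
The first inequality is an equality if and only if $\varepsilon_1$ is normal. The second is an equality if $q/n\to0$.
\end{proposition}

\noindent
Residuals are weighted sums of errors, so one might expect many controls to make them normal enough for least squares to be efficient. By the proposition, this never happens when $q/n$ stays below one. At the other end, the classical bound is attained whenever $q=o(n)$, with no further condition on the controls.

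\paragraph{Heteroskedastic errors.}
Let $\varepsilon_i=\sigma_ie_i$, where $1/C\le\sigma_i\le C$ and the $e_i$ are i.i.d.\ from an unknown law with mean zero, unit variance and bounded fourth moment. Assumption 3 holds if the set of candidate vectors $(\sigma_1,\ldots,\sigma_n)/\sqrt n$ has Euclidean metric entropy $o(n)$. Covering the parameters by a grid verifies this when $\sigma_i$ is
\begin{itemize}
\item constant within each of $o(n)$ known groups;
\item a $C$-Lipschitz function of a fixed number of bounded controls; or
\item a $C$-Lipschitz function of an index in bounded controls, whose coefficients have bounded $\ell_1$ norm and $o(n/\log n)$ nonzero entries.
\end{itemize}
Put $\Omega:=\var(\varepsilon)$. The conditional variance of infeasible generalized least squares is the inverse of $x'(M\Omega M)^+x$, where $+$ denotes the Moore--Penrose inverse. The Cram\'er--Rao inequality gives $J_t\succeq(M(\Omega+tI)M)^+$, with equality under normality. Since $\Omega\succeq I/C^2$,
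$$
\I_*\ \ge\ \lim_n\ \E\big(x'(M\Omega M)^+x\big)/n .
$$
So $\hat\beta$ is at least as precise as generalized least squares with known variances. The two have the same asymptotic variance when the errors are normal.

This example also shows that the order $o(n)$ in Assumption 3 is sharp. Take no controls, $S=I$ and normal errors. Let $\sigma_i\in\{1,2\}$ be unknown for a fraction $c$ of the observations, and let $\sigma_i=1$ for the rest. This class has entropy at most $cn\log2$. If the unknown scales are drawn by fair coin tosses, the information for known scales concentrates at $1-c+5c/8$. The errors then follow normal mixtures, and their information is $1-c+c\mathcal J(U)$, where $U$ is an equal mixture of $N(0,1)$ and $N(0,4)$. Fisher information is strictly convex here, so $\mathcal J(U)<5/8$. Theorem \ref{t1}, applied to the mixture, rules out an estimator that attains the known-scale bound uniformly over the class.

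\paragraph{Fixed-effect models.}
Consider a short panel in which the error vectors are i.i.d.\ across individuals, with unrestricted serial dependence and bounded fourth moments. Assumption 3 again holds by compactness. With two waves, individual effects as the only controls, and identically distributed regressors,
$$
\I_*=\tfrac12\,\E\big((\Delta V)^2\big)\,\mathcal J(\Delta\varepsilon),
$$
where $\Delta$ is the first difference. This is the familiar bound for the differenced model. For independent standard Laplace errors, $\var(\Delta\varepsilon)=4$ and $\mathcal J(\Delta\varepsilon)=\frac12\int_0^\infty z^2e^{-z}(1+z)^{-1}dz\approx0.298$. The variance of least squares then exceeds the bound by about $19\%$.

Now add a second large set of effects, for firms or teachers, say. The likelihood of the residuals no longer factors into independent pieces, and classical theory does not apply. Theorems \ref{t1}--\ref{t3} continue to hold, with no condition on the mobility network beyond $q/n\le1-1/C$.

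\section{Conclusion}

When the regressor of interest contains noise that is independent of the errors, the efficiency bound with proportionally many controls is $1/\I_*$. A single estimator attains it for every design and over every class of error laws of entropy $o(n)$. It improves strictly on least squares under every non-normal i.i.d.\ law covered by our assumptions, and it matches or improves on infeasible generalized least squares.

Two questions remain open. One is the corresponding theory when the error law also depends on the regressor of interest. The other is whether the bound can be attained in polynomial time for general error laws. We have not studied finite-sample performance.

\appendix
\section{Proofs}

\subsection{Preliminaries}

For a positive-definite matrix $\Gamma$, let $u_\Gamma:=M(\varepsilon+\Gamma^{1/2}Z)$ have density $p_\Gamma$ on $\mathcal M$. Put $\ell_\Gamma:=-\log p_\Gamma$ and $\rho_\Gamma:=\nabla\ell_\Gamma$. Let $J_\Gamma$ be the second-moment matrix of $\rho_\Gamma(u_\Gamma)$, and let $H_\Gamma:=\E\ell_\Gamma(u_\Gamma)$ be the entropy. A subscript $t$ stands for $tI$. If $\Gamma\succeq tI$, then $p_\Gamma$ is the density $p_t$ for the error law $F*N(0,\Gamma-tI)$, so statements about $p_t$ carry over to $p_\Gamma$.

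Write $u:=u_t$, $\rho:=\rho_t(u)$ and $\xi:=MZ/\sqrt t$. Differentiating \eqref{density} gives
\begin{equation}\label{tweedie}
\rho=\E(\xi\mid u),\qquad \nabla^2\ell_t(u)=M/t-\var(\xi\mid u).
\end{equation}
Hence $J_t\preceq M/t$ and $\E(\rho_i^4)\le3/t^2$. Also, for all $u,w\in\mathcal M$,
\begin{equation}\label{concave}
\ell_t(u+w)\le\ell_t(u)+\rho_t(u)'w+\|w\|^2/(2t).
\end{equation}
Integration by parts gives $\E(\rho'u)=m$, so $\tr J_t\ge m^2/\E\|u\|^2$. Thus $\I_n(t)$ is bounded away from zero for $t\le2$, and it is at most $\|S\|/t$.

The score of a sum of independent vectors is the conditional mean of the score of one summand. So $J_\Gamma$ is nonincreasing in $\Gamma$. The entropy $H_\Gamma$ is nondecreasing in $\Gamma$. We use three standard identities for Gaussian smoothings of laws with finite second moments:
\begin{align}
\frac d{d\mu}H_{\Gamma+\mu S}&=\tfrac12\tr(SJ_{\Gamma+\mu S}),\label{bruijn}\\
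\frac d{dt}\tr J_t&=-\E\|\nabla^2\ell_t(u_t)\|_F^2,\label{villani}\\
\frac d{dt}D(p_t\,\|\,\hat p_t)&=-\tfrac12\E\|\rho_t(u_t)-\hat\rho_t(u_t)\|^2 ,\label{verdu}
\end{align}
where $D$ is relative entropy. The first is de Bruijn's identity (Palomar and Verd\'u 2006). For the second see Villani (2000) and Payar\'o and Palomar (2009), and for the third see Verd\'u (2010). From \eqref{bruijn} and monotonicity, for $\mu>0$,
\begin{equation}\label{sandwich}
\tfrac12\mu n\,\I_n(t+\mu\|S\|)\ \le\ H_{tI+\mu S}-H_t\ \le\ \tfrac12\mu n\,\I_n(t).
\end{equation}

Finally, expanding the square over strata shows that $\var(V'AV)$ is at most a constant times $\|A\|_F^2$ for any nonrandom $A$. In particular,
\begin{equation}\label{vv}
\|\hat v\|^2=\tr(MS)+O_p(\sqrt n).
\end{equation}

\subsection{Proof of Theorem \ref{t1}}

Projecting $\tilde\beta$ on the interval $|b-\beta_0|\le K/\sqrt n$ gives an estimator whose scaled squared error is at most the loss in the theorem. So assume that $\tilde\beta$ lies in this interval. Give $\beta$ the squared-cosine prior on the interval, which has Fisher information $n\pi^2/K^2$. Independently, let $W\gamma\sim N(0,s^2(I-M))$.

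Given $\beta$, $x$ and the errors, $(I-M)y$ is normal with covariance $s^2(I-M)$ and a mean that does not depend on $s$. Replacing this mean by zero changes the joint law by an amount that vanishes in total variation as $s\to\infty$. After the replacement, $\tilde\beta$ is a randomized function of $(x,My)$. The loss is bounded, so the supremum in the theorem is at least the Bayes risk based on $(x,My)$.

Given $x$, the density of $My$ is $p_t(\,\cdot-\hat v\beta)$. It is smooth and positive, and the information for $\beta$ is $\E(\hat v'J_t\hat v)=n\I_n(t)$. The van Trees inequality (Gill and Levit 1995) bounds the Bayes mean squared error below by the inverse of the sum of the two informations. This proves the claim for $t>0$. If $F$ has a density, then $F^t\to F$ in total variation as $t\downarrow0$ for fixed $n$. The risks therefore converge uniformly in $(\beta,\gamma)$, which gives the case $t=0$. \qed

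\subsection{Two lemmas}

In this subsection $\tau\in[\tau_0,1]$ for a fixed $\tau_0>0$. Constants $B$ depend only on $C$ and $\tau_0$ and may change from line to line.

\begin{lemma}\label{l1}
Let Assumptions 1--3 hold and let $t$ be uniform on $[\tau,2\tau]$. Then
\begin{itemize}
\item[(a)] $\E\|\hat\rho_t(u)-\rho\|^2\le Bn\eta_n^2$;
\item[(b)] $\E\|\var(\xi\mid u,t)\|_F^2\le Bn$;
\item[(c)] $\E|\rho'S\rho-n\I_n(t)|\le Bn^{3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose $k$ with $d(F,F_k)\le\eta_n$, and let $p^k_\tau$ be the density \eqref{density} for $F_k$. Joint convexity of relative entropy, applied to an optimal coupling, gives $D(p_\tau\|p_\tau^k)\le n\eta_n^2/(2\tau)$. Since $\hat p_\tau\ge p^k_\tau/N$,
$$
D(p_\tau\|\hat p_\tau)\le\log N+n\eta_n^2/(2\tau).
$$
Now integrate \eqref{verdu} over $[\tau,2\tau]$.

(b) By \eqref{villani}, $\int_\tau^{2\tau}\E\|\nabla^2\ell_t(u_t)\|_F^2\,dt\le\tr J_\tau\le n/\tau$. Combine this with \eqref{tweedie}.

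(c) Fix $t$ for the moment. We first show that $\var(\ell_t(u))\le Bn$. The variable $\ell_t(u)$ is square integrable, because $\ell_t$ is bounded below and, by \eqref{concave}, grows at most quadratically. Redraw $(\varepsilon_i,Z_i)$ independently in stratum $g$, and let $w_g$ be the resulting change in $\varepsilon+\sqrt tZ$. By \eqref{concave}, the increase in $\ell_t(u)$ is at most $|\rho'w_g|+\|w_g\|^2/(2t)$. This has a bounded second moment, because $w_g$ has at most $C$ nonzero entries and the entries of $\rho$ and $w_g$ have bounded fourth moments. The Efron--Stein inequality bounds the variance by the sum over strata of the expected squared positive parts of these increases (Boucheron, Lugosi and Massart 2013, Theorem 3.1). The variance bound follows.

Put $\lambda:=n^{-1/4}$ and $\Gamma:=t(I+\lambda S)^2$, so that $u_\Gamma=u+\lambda\sqrt t\,MSZ$. The matrix $\Gamma$ is bounded, dominates $tI$ and is block diagonal across strata. Hence $\var(\ell_\Gamma(u_\Gamma))\le Bn$ as well. Define
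$$
A:=\lambda\sqrt t\,\rho'SZ,\qquad X:=A+\tfrac12\lambda^2\|SZ\|^2+\ell_t(u)-\ell_\Gamma(u_\Gamma).
$$
Since $\E(Z\mid u)=\sqrt t\rho$, we have $\E(A\mid u)=\lambda t\,\rho'S\rho$ and $\E(A)=\lambda tn\I_n(t)$. By \eqref{concave}, $X\ge\ell_t(u_\Gamma)-\ell_\Gamma(u_\Gamma)$. Therefore
$$
\E(e^{-X})\le\E\big(p_t(u_\Gamma)/p_\Gamma(u_\Gamma)\big)=1,
$$
and so $\E|X|\le\E(X)+2$. Moreover $\Gamma\succeq tI+2\lambda tS$, so \eqref{sandwich} yields
$$
\E(X)=\lambda tn\I_n(t)+\tfrac12\lambda^2\tr(S^2)-(H_\Gamma-H_t)\le\lambda tn\{\I_n(t)-\I_n(t+B\lambda)\}+B\lambda^2n .
$$
Solving the definition of $X$ for $A$ and using the two variance bounds,
$$
\E|A-\E A|\le2\E|X|+B\lambda^2n+B\sqrt n .
$$
Condition on $u$, apply Jensen's inequality and divide by $\lambda t$. This gives
$$
\E|\rho'S\rho-n\I_n(t)|\le2n\{\I_n(t)-\I_n(t+B\lambda)\}+Bn^{3/4}.
$$
The function $\I_n$ is nonnegative and nonincreasing. The integral over $[\tau,2\tau]$ of the term in braces is therefore at most $B\lambda\I_n(\tau)$. Averaging over $t$ proves (c).
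\end{proof}

By Lemma \ref{l1} and Markov's inequality, there are sets $\mathcal T_n\subset[\tau,2\tau]$ with $\Pr(t\in\mathcal T_n)\to1$ such that, uniformly over fixed $t\in\mathcal T_n$,
\begin{equation}\label{good}
\E\|\hat\rho_t(u)-\rho\|^2=o(n),\quad \E\|\var(\xi\mid u)\|_F^2=o(n^2),\quad \E|\rho'S\rho-n\I_n(t)|=o(n).
\end{equation}

\begin{lemma}\label{l2}
Let Assumptions 1--3 hold. Let $t=t_n\in\mathcal T_n$ be nonrandom, let $h=h_n$ be bounded, and put $\Lambda:=\hat v'\rho/\sqrt n$. Then $\Lambda/\sqrt{\I_n(t)}\overset d\to N(0,1)$ and
$$
\log\frac{p_t(u-h\hat v/\sqrt n)}{p_t(u)}=h\Lambda-\tfrac12h^2\I_n(t)+o_p(1).
$$
\end{lemma}

\begin{proof}
By passing to subsequences, we may assume that $h$ and $t$ converge, that $\I_n(t)\to\iota>0$, and that $\tr(MS)/(nt)\to\kappa$. Let $L$ be the ratio of densities in the statement. By \eqref{density} and the independence of $V$ from $(\varepsilon,Z)$,
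\begin{equation}\label{LR}
L=\E\Big(\exp\Big\{\frac{h\,\hat v'\xi}{\sqrt n}-\frac{h^2\|\hat v\|^2}{2nt}\Big\}\ \Big|\ u,V\Big).
\end{equation}
Let $\xi^1$ and $\xi^2$ be independent draws from the conditional law of $\xi$ given $u$, and independent of $V$. Put $A_j:=\hat v'\xi^j/\sqrt n$. Since $\rho$ and $\xi^j$ lie in $\mathcal M$, we have $\Lambda=V'\rho/\sqrt n$ and $A_j=V'\xi^j/\sqrt n$.

Write $\Psi:=\var(\xi\mid u)$. Given $u$, the variable $\rho'S(\xi^j-\rho)$ has second moment at most $B\|\rho\|^2\|\Psi\|_F$. The variable $(\xi^1-\rho)'S(\xi^2-\rho)$ has second moment at most $B\|\Psi\|_F^2$. By \eqref{good}, both variables are $o_p(n)$. Each $\xi^j$ is unconditionally $N(0,M/t)$. It follows that
$$
\frac{\rho'S\rho}n,\ \ \frac{\rho'S\xi^j}n,\ \ \frac{(\xi^1)'S\xi^2}n\ \overset p\to\ \iota,\qquad\qquad \frac{(\xi^j)'S\xi^j}n\ \overset p\to\ \kappa .
$$
These are the covariances of $(\Lambda,A_1,A_2)$ given $(u,\xi^1,\xi^2)$. Conditionally, this vector is a sum over independent strata. Lyapunov's condition holds in probability, because $\sum_i\{\rho_i^4+(\xi_i^j)^4\}=O_p(n)$. Hence
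$$
(\Lambda,A_1,A_2)\overset d\to(G,\,G+G_1,\,G+G_2),
$$
where $G,G_1,G_2$ are independent centered normal variables with variances $\iota$, $\kappa-\iota$ and $\kappa-\iota$. This proves the first claim.

For the second, put $\tilde L:=\exp(h\Lambda-h^2\iota/2)$ and
$$
D_j:=\exp\{hA_j-h^2\|\hat v\|^2/(2nt)\}-\tilde L .
$$
By \eqref{vv}, $\|\hat v\|^2/(nt)\overset p\to\kappa$. So the event $E:=\{\|\hat v\|^2\le(\kappa+1)nt\}$, which depends only on $V$, has probability tending to one. By \eqref{LR} and conditional independence,
$$
\E\big((L-\tilde L)^21_E\big)=\E(D_1D_21_E).
$$
Given $V$, the variable $A_j$ is centered normal, with variance at most $\kappa+1$ on $E$. Also $\Lambda=\E(A_j\mid u,V)$. By Jensen's inequality, $D_j1_E$ has a bounded fourth moment, so $D_1D_21_E$ is uniformly integrable. Writing $h$ also for its limit, we obtain
$$
\E(D_1D_21_E)\to\E\big(e^{2hG-h^2\iota}\big)\prod_{j=1}^2\E\big(e^{hG_j-h^2(\kappa-\iota)/2}-1\big)=0 .
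$$
Thus $L-\tilde L\overset p\to0$. Since $\log\tilde L=O_p(1)$, the expansion follows.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

First let $\tau\in[\tau_0,1]$, and take any sequence of models that satisfy the assumptions. It suffices to argue conditionally on $t$, along an arbitrary sequence $t\in\mathcal T_n$. Write $\iota_n:=\I_n(t)$ and $\Lambda(b):=\hat v'\rho_t(u(b))/\sqrt n$.

Let $P_b$ be the law of $(x,u(0))$ when the coefficient is $b$. Given $x$, its density is $p_t(u(b))$. Under $P_b$, the pair $(V,u(b))$ has the law of $(V,u)$, so Lemma \ref{l2} applies at every $b$. For nonrandom $b=\beta+h/\sqrt n$ with $h$ bounded, the lemma gives, under $P_\beta$,
\begin{equation}\label{lan}
\log(dP_b/dP_\beta)=h\Lambda(\beta)-\tfrac12h^2\iota_n+o_p(1).
\end{equation}
By Le Cam's first lemma, $P_b$ and $P_\beta$ are mutually contiguous.

Let $b':=b+n^{-1/2}$. Under $P_b$, and hence under $P_\beta$,
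$$
\log(dP_{b'}/dP_b)=\Lambda(b)-\tfrac12\iota_n+o_p(1).
$$
Subtracting \eqref{lan} at $h$ from \eqref{lan} at $h+1$ shows that the left side also equals $\Lambda(\beta)-h\iota_n-\iota_n/2+o_p(1)$. Therefore
\begin{equation}\label{lin}
\Lambda(b)=\Lambda(\beta)-h\iota_n+o_p(1).
\end{equation}

Under $P_b$, the difference $T(b)-\Lambda(b)$ is distributed as $V'(\hat\rho_t(u)-\rho)/\sqrt n$, with $V$ independent of $u$. Its second moment is at most $\|S\|\,\E\|\hat\rho_t(u)-\rho\|^2/n$, which vanishes by \eqref{good}. By contiguity and \eqref{lin}, under $P_\beta$,
\begin{equation}\label{Tlin}
T(\beta+h/\sqrt n)=\Lambda(\beta)-h\iota_n+o_p(1).
\end{equation}

The error of least squares is $V'M\varepsilon/\|\hat v\|^2$. It is $O_p(n^{-1/2})$, by \eqref{vv} and because $\E((V'M\varepsilon)^2)\le\|S\|\,\E\|\varepsilon\|^2$. With probability arbitrarily close to one, $\bar h:=\sqrt n(\bar\beta-\beta)$ thus takes one of a bounded number of bounded nonrandom values. So \eqref{Tlin} holds at $\bar h$ and at $\bar h+1$. This gives $\hat\I=\iota_n+o_p(1)$ and
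\begin{equation}\label{expand}
\sqrt n(\hat\beta-\beta)=\bar h+\frac{\Lambda(\beta)-\bar h\iota_n}{\iota_n}+o_p(1)=\frac{\Lambda(\beta)}{\iota_n}+o_p(1).
\end{equation}
Both conclusions now follow from Lemma \ref{l2}.

It remains to let $\tau_0$ shrink. Consider the Kolmogorov distance between the law of $\sqrt{n\I_n(t)}(\hat\beta-\beta)$ and $N(0,1)$, plus $\E\min\{|\hat\I/\I_n(t)-1|,1\}$. Let $e_n(\tau_0)$ be its supremum over $\tau\in[\tau_0,1]$ and over all models, classes and nets that satisfy the assumptions with the given $C$ and $\eta_n$. The sequence of models above was arbitrary, so $e_n(\tau_0)\to0$ for each $\tau_0>0$. Hence there is $\underline\tau_n\to0$ with $e_n(\underline\tau_n)\to0$. \qed

\subsection{Proof of Theorem \ref{t3}}

We have $d(F^t,F)\le\sqrt t$. Theorem \ref{t1} therefore gives $R(\tilde\beta)\ge1/\I(t)$ for all sufficiently small $t$ at each fixed radius $r$. Letting $t\downarrow0$ gives the lower bound.

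For the upper bound, let $d(\tilde F,F)\le r\le1$, and mark quantities computed under $\tilde F$ with a tilde. Fix $s\in(0,1]$ and $\Gamma\succeq sI$. Couple the errors optimally and use the same $Z$ for both. Nonnegativity of relative entropy and \eqref{concave} give
$$
\tilde H_\Gamma\le\E\ell_\Gamma(\tilde u_\Gamma)\le H_\Gamma+nr/\sqrt s+nr^2/(2s),
$$
where we used $\tr J_\Gamma\le n/s$. The same holds with the two laws exchanged. Apply this at $\Gamma=sI$ and at $\Gamma=sI+\mu S$ with $\mu:=s/\|S\|$. Then \eqref{sandwich} yields
$$
\tilde\I_n(s)\ge\I_n(2s)-B_sr,
$$
where $B_s$ depends only on $s$ and $C$. Eventually $t\le2\tau_n\le s$, so that $\tilde\I_n(t)\ge\tilde\I_n(s)$. Theorem \ref{t2} holds uniformly and the loss is bounded. For small $r$, the limiting supremum of the risk is thus at most $1/(\I(2s)-B_sr)$, for every $K$. Let $r\downarrow0$ and then $s\downarrow0$. \qed

\subsection{Proof of Theorem \ref{t4}}

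(i) Condition on $(\varepsilon,Z,t)$. Then $r:=r(\beta)$ is nonrandom, and $\hat v'r=V'r$ has variance $\Sigma:=r'Sr$. Let $A$ be diagonal with entries $r_i^2/M_{ii}$, so that $\|A\|\le C\log^2n$. We have
$$
\hat\Sigma(\beta)=(W\alpha)'AMV+V'AMV .
$$
Its mean is $\Sigma$ and its variance is $O(n\log^4n)$. Hence
$$
\max\{\hat\Sigma(\beta),n^{3/4}\}/\max\{\Sigma,n^{3/4}\}\overset p\to1 .
$$
If $\Sigma\le\sqrt n$, then $Q(\beta)\overset p\to0$ by Chebyshev's inequality. If $\Sigma>\sqrt n$, then $\sum_ir_i^4/\Sigma^2\le C\log^2n/\sqrt n$, and $V'r/\sqrt\Sigma$ is asymptotically standard normal by Lyapunov's theorem. All these bounds are uniform in the conditioning variables, which proves (i).

(ii) Let $\tau\in[\tau_0,1]$, $t\in\mathcal T_n$ and $b=\beta+h/\sqrt n$, and work first under $P_b$. By \eqref{tweedie}, $\E\max_i|\rho_i|\le\E\max_i|\xi_i|=O(\sqrt{\log n})$. So $\rho$ belongs to the convex set that defines $r(b)$ with probability tending to one. On that event, $\|r(b)-\rho\|\le\|\hat\rho_t(u)-\rho\|$. Using \eqref{good} and the moments of $\hat\Sigma$ found in (i),
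$$
\hat v'r(b)/\sqrt n=\Lambda(b)+o_p(1),\qquad \hat\Sigma(b)/n=\iota_n+o_p(1).
$$
By contiguity these also hold under $P_\beta$. From \eqref{lin} and \eqref{expand}, both $Q(b)$ and $(n\hat\I)^{1/2}(\hat\beta-b)$ equal $(\Lambda(\beta)-h\iota_n)/\sqrt{\iota_n}+o_p(1)$. Finish with the diagonal argument used for Theorem \ref{t2}, taking the supremum also over $|h|\le1/\tau_0$. \qed

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{p1}]
(i) The density $p_t$ is log-concave by Pr\'ekopa's theorem. It is also a mixture of functions $u\mapsto e^{-\psi(u+w)}$, each of which becomes log-convex when multiplied by $e^{C\|u\|^2/2}$. Mixtures preserve log-convexity, so $0\preceq\nabla^2\ell_t\preceq CM$. By \eqref{villani}, $\tr(J_s-J_t)\le C^2nt$ for $0<s<t$. Since $J_s\succeq J_t$, it follows that $0\le\I_n(0)-\I_n(t)\le C^2\|S\|t$.

(ii) Let $\I^G_n\to\I^G$ be the information functions of $G$. Each $\I_n^G$ is continuous on $(0,\infty)$, by \eqref{villani} and the monotonicity of $J_t$. So $\I_n(0)=\I^G_n(s)\to\I^G(s)$, while $\I_*$ is the right limit of $\I^G$ at $s$. A monotone function has at most countably many discontinuities.
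\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Put $j_t:=\mathcal J(\varepsilon_1+\sqrt tZ_1)$. It increases to $\mathcal J(\varepsilon_1)$ as $t\downarrow0$, by monotonicity and lower semicontinuity. The score $\rho$ is $M$ times the conditional mean, given $u$, of the score of $\varepsilon+\sqrt tZ$. Together with the Cram\'er--Rao inequality, this gives
$$
M/(\sigma^2+t)\preceq J_t\preceq j_tM .
$$
The two inequalities for $\I_*$ follow, and both are equalities under normality.

For $M_{ii}>0$, let $U_i:=u_i/M_{ii}$ be the leave-one-out residual. It equals $\varepsilon_i$ plus an independent centered variable, and its variance is $(\sigma^2+t)/M_{ii}$. Integration by parts along the $i$th column of $M$ gives $\E(\rho_i\phi(U_i))=\E\phi'(U_i)$. Hence
\begin{equation}\label{loo}
(J_t)_{ii}\ge\mathcal J(U_i).
\end{equation}

Suppose that $\varepsilon_1$ is not normal. Since $\tr M\ge n/C$, at least $n/(2C)$ indices have $M_{ii}\ge1/(2C)$. We claim that, for some $c>0$, $\mathcal J(U_i)\ge1/\var(U_i)+c$ for all such indices, all $n$ and all $t\le1$. If not, there is a sequence of these variables with $\mathcal J(U_i)\var(U_i)\to1$. Their variances are bounded, so a subsequence converges in law to a variable $U$ that is $\varepsilon_1$ plus an independent summand. By lower semicontinuity, $\mathcal J(U)\var(U)\le1$, so $U$ is normal. Cram\'er's decomposition theorem then makes $\varepsilon_1$ normal, a contradiction.

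By the claim and \eqref{loo}, the positive-semidefinite matrix $J_t-M/(\sigma^2+t)$ has trace at least $cn/(2C)$. Since $S\succeq I/C$, we get $\I_*\ge a/\sigma^2+c/(2C^2)$.

Finally, suppose that $q/n\to0$. Then $M_{ii}\to1$ uniformly outside a set of $o(n)$ indices. For the remaining indices, $U_i-\varepsilon_i-\sqrt tZ_i\to0$ in mean square. By \eqref{loo} and lower semicontinuity, $\tr(j_tM-J_t)=o(n)$. This matrix is positive semidefinite, so $\I(t)=aj_t$. Let $t\downarrow0$.
\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Athey, S., P. J. Bickel, A. Chen, G. W. Imbens and M. Pollmann (2023). Semi-parametric estimation of treatment effects in randomised experiments. \emph{J. R. Stat. Soc. B} 85.

Barbier, J., F. Krzakala, N. Macris, L. Miolane and L. Zdeborov\'a (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{PNAS} 116.

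Barbier, J. and N. Macris (2019). The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. \emph{Probab. Theory Related Fields} 174.

Bean, D., P. J. Bickel, N. El Karoui and B. Yu (2013). Optimal M-estimation in high-dimensional regression. \emph{PNAS} 110.

Bellec, P. C. and T. Koriyama (2025). Error estimation and adaptive tuning for unregularized robust M-estimator. \emph{J. Mach. Learn. Res.} 26.

Bickel, P. J. (1982). On adaptive estimation. \emph{Ann. Statist.} 10.

Boucheron, S., G. Lugosi and P. Massart (2013). \emph{Concentration Inequalities}. Oxford University Press.

Carroll, R. J. (1982). Adapting for heteroscedasticity in linear models. \emph{Ann. Statist.} 10.

Cattaneo, M. D., M. Jansson and W. K. Newey (2018). Inference in linear regression models with many covariates and heteroscedasticity. \emph{J. Amer. Statist. Assoc.} 113.

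Compton, S. and T. Schramm (2026). Algorithms for adaptive and heteroskedastic linear regression at the computational threshold. arXiv:2608.18402.

Diaconis, P. and D. Freedman (1984). Asymptotics of graphical projection pursuit. \emph{Ann. Statist.} 12.

Dobriban, E., W. J. Su, Y. Yang and Z. Zhang (2018). Robust inference under heteroskedasticity via the Hadamard estimator. arXiv:1807.00347.

Donoho, D. and A. Montanari (2016). High dimensional robust M-estimation: asymptotic variance via approximate message passing. \emph{Probab. Theory Related Fields} 166.

El Karoui, N., D. Bean, P. J. Bickel, C. Lim and B. Yu (2013). On robust regression with high-dimensional predictors. \emph{PNAS} 110.

Feng, O. Y., Y.-C. Kao, M. Xu and R. J. Samworth (2024). Optimal convex M-estimation via score matching. arXiv:2403.16688.

Gill, R. D. and B. Y. Levit (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1.

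Jochmans, K. (2022). Heteroscedasticity-robust inference in linear regression models with many covariates. \emph{J. Amer. Statist. Assoc.} 117.

Kline, P., R. Saggio and M. S{\o}lvsten (2020). Leave-out estimation of variance components. \emph{Econometrica} 88.

Koles\'ar, M., P. Min, W. Wang and Y. Zhang (2026). Cluster-robust inference for quadratic forms. arXiv:2602.13537.

Lei, L., P. J. Bickel and N. El Karoui (2018). Asymptotics for high dimensional regression M-estimates: fixed design results. \emph{Probab. Theory Related Fields} 172.

Lov\'asz, L. and S. Vempala (2006). Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. \emph{Proc. 47th IEEE FOCS}.

Palomar, D. P. and S. Verd\'u (2006). Gradient of mutual information in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory} 52.

Payar\'o, M. and D. P. Palomar (2009). Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory} 55.

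Polyanskiy, Y. and Y. Wu (2016). Wasserstein continuity of entropy and outer bounds for interference channels. \emph{IEEE Trans. Inform. Theory} 62.

Reeves, G. (2017). Conditional central limit theorems for Gaussian projections. \emph{Proc. IEEE ISIT}.

Robins, J. M., S. D. Mark and W. K. Newey (1992). Estimating exposure effects by modelling the expectation of exposure conditional on confounders. \emph{Biometrics} 48.

Robinson, P. M. (1987). Asymptotically efficient estimation in the presence of heteroskedasticity of unknown form. \emph{Econometrica} 55.

Rosenbaum, P. R. (2002). Covariance adjustment in randomized experiments and observational studies. \emph{Statist. Sci.} 17.

Stein, C. (1956). Efficient nonparametric testing and estimation. \emph{Proc. Third Berkeley Symp.} 1.

Stone, C. J. (1975). Adaptive maximum likelihood estimators of a location parameter. \emph{Ann. Statist.} 3.

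Verd\'u, S. (2010). Mismatched estimation and relative entropy. \emph{IEEE Trans. Inform. Theory} 56.

Villani, C. (2000). A short proof of the ``concavity of entropy power''. \emph{IEEE Trans. Inform. Theory} 46.

Yang, Y. and A. Barron (1999). Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.} 27.

Zhou, J., R. Venkataramanan and H. Zou (2026). Precise asymptotics for dense high-dimensional Huber regression under heteroscedasticity. arXiv:2610.20798.
\par}

\end{document}
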